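# The fibres of the argument shift map of a compact Lie algebra

Claude

*Autonomous unpublished manuscript*

Let $K\ne\{1\}$ be a compact, connected, simply connected Lie group, let $G$ be its complexification and let $\mathfrak k\subset\mathfrak g$ be their Lie algebras. We set $\mathfrak p=i\mathfrak k$; the Killing form defines a norm $|\ |$ on $\mathfrak p$. Let $\mathfrak a$ be a maximal abelian subspace of $\mathfrak p$, let $\mathfrak t=\mathfrak a+i\mathfrak a$, $r=\dim\mathfrak a$, and let $\nu$ be the number of positive roots. We choose the root vectors $e_\alpha$ of a Chevalley basis so that $\mathfrak p$ is spanned by $\mathfrak a$ and the elements $e_\alpha+e_{-\alpha}$, $i(e_\alpha-e_{-\alpha})$. Let $\mathfrak s\subset\mathfrak p$ be spanned by $\mathfrak a$ and the $e_\alpha+e_{-\alpha}$. (For $K=SU(n)$, $\mathfrak p$ and $\mathfrak s$ consist of the Hermitian and the real symmetric matrices of trace $0$.) Let $f_1,\dots,f_r$ be homogeneous generators of $\mathbf C[\mathfrak g]^G$ which are real on $\mathfrak p$. Their degrees $d_j$ satisfy $d_j\ge2$ and $\sum_jd_j=r+\nu$. We set $\chi=(f_1,\dots,f_r)$. An element of $\mathfrak g$ is called regular if its centralizer has dimension $r$.

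We fix $a\in\mathfrak a$ and an integer $k\ge1$. The subscript $<k$ will indicate polynomials in $z$ of degree $<k$. We set
$$V=az^k+\mathfrak p[z]_{<k},\qquad V'=az^k+\mathfrak s[z]_{<k},$$
$$\mathcal C=\{c=(c_1,\dots,c_r);\ c_j\in f_j(a)z^{kd_j}+\mathbf R[z]_{<kd_j}\},$$
and we define $\Phi:V\to\mathcal C$ by $x\mapsto\chi(x)$. When $k=1$ we identify $V$ with $\mathfrak p\cong\mathfrak k^*$ by $x+za\mapsto x$. The components of $\Phi$ are then the commuting Hamiltonians obtained by Mishchenko and Fomenko [MF] by shifting the argument. For general $k$ they are the Hamiltonians of the classical Gaudin system (see Section 11). We are concerned with three global questions about these integrable systems. What is the image of $\Phi$? Are its fibres connected? Do the Liouville tori form a single family?

We say that $c\in\mathbf R[z]^r$ is *hyperbolic* if $c(t)\in\chi(\mathfrak a)$ for all $t\in\mathbf R$. Let $\mathcal H$ be the set of hyperbolic elements of $\mathcal C$. Clearly $\Phi(V)\subset\mathcal H$.

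If $K=SU(n)$, then $\Phi(x)$ amounts to the plane curve $\det(\lambda-x(z))=0$, and "hyperbolic" means that all roots $\lambda$ are real when $z$ is real. In this case the equality $\Phi(V')=\mathcal H$ is, for $k=1$, the theorem of Helton and Vinnikov [HV] which settled the Lax conjecture [LPR]; for general $k$ it is due to Hanselka [H]. For $k=1$ and a smooth curve, the connectedness of the fibre follows from the work of Dubrovin [D] and Vinnikov [V]. The connectedness of the space of strictly hyperbolic polynomials is due to Nuij [N]. For general $K$, the critical points of the argument shift map and their local types are studied in [B], [BO], [BI]; see also the problem list [BIT]. In this paper we answer the three questions for every $K$.

**Theorem.** *(a) We have $\Phi(V)=\Phi(V')=\mathcal H$.*

*(b) For any $c\in\mathcal H$, the fibre $\Phi^{-1}(c)$ is connected.*

*(c) Assume that $a$ is regular. The set $\mathcal R$ of regular values of $\Phi$ lying in $\mathcal H$ is connected and is dense in $\mathcal H$. For $c\in\mathcal R$, the fibre $\Phi^{-1}(c)$ is a single torus of dimension $k\nu$, and exactly $2^{k\nu}$ of its points lie in $V'$.*

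*(d) Assume that $a$ is regular and $k=1$. Let $\mathcal O\subset\mathfrak p$ be a $K$-orbit of regular elements and let $\mathcal C_{\mathcal O}=\{c\in\mathcal C;c(0)=\chi(\mathcal O)\}$. The regular values of $\Phi:\mathcal O\to\mathcal C_{\mathcal O}$ lying in $\Phi(\mathcal O)$ form a connected set.*

Thus (a) is the analogue of the Lax conjecture for an arbitrary root system. In (a) and (b), $a$ may be singular and the discriminant of $c$ may vanish identically. When $k=1$ each fibre lies in one $K$-orbit, so (b) applies to the argument shift system on every orbit. We do not know of an earlier proof of the theorem for general $K$, nor of (b) for $SU(n)$ without a hypothesis on the curve.

To prove (b) we show that any two points of a fibre are related by finitely many modifications, each given by a point of an affine Springer fibre attached to a point of the upper half plane. We then move that point to the real axis, where the modification tends to the identity.

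**2.** We will use the following standard facts. Any element of $\mathfrak p$ is $K$-conjugate to an element of $\mathfrak a$. Two elements of $\mathfrak p$ with the same image under $\chi$ are $K$-conjugate. The centralizer $K_a$ of $a$ in $K$ is connected.

For $c\in\mathbf R[z]^r$ we set
$$\mathcal F_c=\{x\in\mathfrak p[z];\ \chi(x)=c\}.$$
There is a linear form $q$ on $\mathbf R^r$, involving only the coordinates with $d_j=2$, such that $|y|^2=q(\chi(y))$ for $y\in\mathfrak p$. Thus $|x(t)|^2=q(c(t))$ for $x\in\mathcal F_c$, $t\in\mathbf R$. This bounds the degree of $x$ and its values at real points, hence its coefficients. We obtain:

(a) *If $x_n\in\mathfrak p[z]$ and the $\chi(x_n)$ have bounded degrees and coefficients, then the same holds for the $x_n$.*

In particular $\Phi$ is proper and $\mathcal F_c$ is a compact real algebraic set. Hence the connected components of $\mathcal F_c$ are open and closed. We show:

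(b) *If $c\in\mathcal C$ and $\mathcal F_c$ is nonempty and connected, then so is $\Phi^{-1}(c)$.*

Any $x\in\mathcal F_c$ has degree $\le k$. Its coefficient of $z^k$ has the same image under $\chi$ as $a$, so it is conjugate to $a$. Hence $\mathcal F_c=\mathrm{Ad}(K)\Phi^{-1}(c)$. Suppose that $\Phi^{-1}(c)$ is the disjoint union of closed subsets $Z_1,Z_2$. Each of them is stable under the connected group $K_a$. An element of $K$ which carries a point of $V$ into $V$ lies in $K_a$. Hence $\mathcal F_c$ is the disjoint union of the compact sets $\mathrm{Ad}(K)Z_1$, $\mathrm{Ad}(K)Z_2$, and one of them is empty. This proves (b).

We regard $K$ as an algebraic group over $\mathbf R$, embedded in some $SO(m)$. Let $K(z)$ be its group of $\mathbf R(z)$-points and let $\mathfrak p(z)=\mathbf R(z)\otimes\mathfrak p$. As in [H], we first work over $\mathbf R(z)$ and remove the denominators afterwards.

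**Lemma 3.** *(a) If $c$ is hyperbolic, there exists $\xi\in\mathfrak p(z)$ with $\chi(\xi)=c$.*

*(b) If $\xi,\xi'\in\mathfrak p(z)$ and $\chi(\xi)=\chi(\xi')$, there exists $w\in K(z)$ with $\xi'=\mathrm{Ad}(w)^{-1}\xi$.*

We use the following theorem of Scheiderer [S]. Let $\mathbf k$ be a field of characteristic $0$ such that $\mathbf k(\sqrt{-1})$ has cohomological dimension $\le1$, and let $Z$ be a homogeneous space of a connected linear algebraic group over $\mathbf k$. If $Z$ has a point over every real closure of $\mathbf k$, then $Z$ has a point over $\mathbf k$. By Tsen's theorem this applies to $\mathbf k=\mathbf R(z)$.

Let $R$ be a real closure of $\mathbf R(z)$. The two conjugacy statements at the beginning of Section 2 are first order statements, so by Tarski's principle they hold for $K(R)$ acting on $R\otimes\mathfrak p$. In particular every element of $\mathfrak p(z)$ is semisimple. If $c$ is hyperbolic, the same principle gives $c(t)\in\chi(R\otimes\mathfrak a)$ for all $t\in R$; we may take $t=z$.

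Over an algebraic closure of $\mathbf R(z)$, the semisimple elements with invariants $c$ form a single closed $G$-orbit. It is defined over $\mathbf R(z)$, it is homogeneous under $K$, and we have just seen that it has a point over each $R$. This proves (a).

In (b), the variety of all $w$ with $\mathrm{Ad}(w)\xi'=\xi$ has a point over each $R$. It is a torsor under the centralizer of $\xi$, which is connected since $\xi$ is a semisimple element of a Lie algebra in characteristic $0$. This proves (b).

**4.** Let $A=\mathbf C[[\epsilon]]$, $F=\mathbf C((\epsilon))$, $L=A\otimes\mathfrak g$. We identify the affine Grassmannian $G(F)/G(A)$ with the set $X$ of lattices $\mathrm{Ad}(g)L$, $g\in G(F)$, as in [L1, §11]. It is the union of the projective varieties
$$X_N=\{L'\in X;\ \epsilon^NL\subset L'\subset\epsilon^{-N}L\},\qquad N\ge1.$$
The group $G(A)$ acts on $X_N$ through the connected algebraic group $G(A/\epsilon^{2N})$. Each orbit contains a lattice $L_\lambda=\mathrm{Ad}(\lambda(\epsilon))L$, where $\lambda$ is a cocharacter of the torus $T$ with Lie algebra $\mathfrak t$.

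Let $\Omega$ be the group of all $u\in G(\mathbf C[\epsilon,\epsilon^{-1}])$ such that $u(1)=1$ and $u(\epsilon)\in K$ for $|\epsilon|=1$. We give it the topology of uniform convergence on the unit circle. The following is the Iwasawa decomposition for loop groups, see [PS, Ch.8].

(a) *The map $u\mapsto\mathrm{Ad}(u)L$ is a bijection $\Omega\to X$. The inverse image $\Omega_N$ of $X_N$ is compact, and $\Omega_N\to X_N$ is a homeomorphism.*

Let $\mathbf C_+$ be the open upper half plane. For $v\in\mathbf C_+$ we set $\zeta_v(z)=(z-v)/(z-\bar v)$. For a rational function $\xi$ of $z$ with values in $\mathfrak g$ or $G$, let $\xi_v$ be its expansion at $v$ in the coordinate $\epsilon=\zeta_v(z)$. It is obtained by substituting $z=(v-\bar v\epsilon)/(1-\epsilon)$.

For $u\in\Omega$ we set $u^v(z)=u(\zeta_v(z))$. Since $|\zeta_v|=1$ on $\mathbf R$, we have $u^v\in K(z)$. Moreover $u^v$ has no poles outside $\{v,\bar v\}$, and its expansion at $v$ is $u$. The set of poles of an element of $\mathfrak p(z)$ or $K(z)$ is stable under complex conjugation. Hence:

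(b) *Let $\xi\in\mathfrak p(z)$, $u\in\Omega$ and $\xi'=\mathrm{Ad}(u^v)^{-1}\xi$. Then $\xi'\in\mathfrak p(z)$, $\chi(\xi')=\chi(\xi)$, and $\xi,\xi'$ have the same poles in $\mathbf C-\{v,\bar v\}$. The element $\xi'$ has no pole at $v,\bar v$ if and only if $\xi_v\in\mathrm{Ad}(u)L$.*

The substitution $\xi\mapsto\xi'$ is a dressing transformation in the sense of soliton theory, see [TU]. The last condition in (b) says that $\mathrm{Ad}(u)L$ lies in the affine Springer fibre [KL] of $\xi_v$.

**5.** We show:

(a) *If $\xi\in\mathfrak p(z)$ and $c=\chi(\xi)$ lies in $\mathbf R[z]^r$, then $\mathcal F_c\ne\emptyset$.*

Since $|\xi(t)|^2=q(c(t))$, the element $\xi$ has no real poles.

Assume first that $\xi$ is regular, as an element of $\mathbf C(z)\otimes\mathfrak g$. Let $v\in\mathbf C_+$ be a pole of $\xi$. We have $\chi(\xi_v)\in A^r$, so Kostant's section [K] provides $\eta\in L$ with $\chi(\eta)=\chi(\xi_v)$. Both $\eta$ and $\xi_v$ are regular semisimple. The elements of $G$ which conjugate one to the other form a torsor under a torus over $F$. This torsor is trivial, since $F$ is a $C_1$ field. Hence $\xi_v$ lies in some lattice in $X$. By 4(a) and 4(b) we can remove the poles $v,\bar v$ without changing $\chi(\xi)$ and without creating new poles in $\mathbf C$. After finitely many steps we obtain an element of $\mathcal F_c$.

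We now consider the general case. Since $\xi$ is semisimple, its centralizer in $\mathfrak p(z)$ contains a regular element $y$. Clearing denominators, we can assume that $y\in\mathfrak p[z]$. Over an algebraic closure of $\mathbf C(z)$, the commuting semisimple elements $\xi,y$ can be conjugated simultaneously into $\mathfrak t$. Their coordinates are then integral over $\mathbf C[z]$, since $\chi(\xi),\chi(y)$ are polynomials and $\chi:\mathfrak t\to\mathbf C^r$ is finite. Hence, for $\delta\in\mathbf R$, the components of
$$c^\delta=\chi(\xi+\delta y)\in\mathbf R(z)^r$$
are integral over $\mathbf C[z]$, so that they are polynomials in $z$. They also depend polynomially on $\delta$.

For all but finitely many $\delta$ the element $\xi+\delta y$ is regular, and by the first part we can choose $x^\delta\in\mathcal F_{c^\delta}$. By 2(a), some sequence of the $x^\delta$ with $\delta\to0$ converges. Its limit lies in $\mathcal F_c$. This proves (a).

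From (a), Lemma 3(a) and the equality $\mathcal F_c=\mathrm{Ad}(K)\Phi^{-1}(c)$ in the proof of 2(b), we deduce:

(b) $\Phi(V)=\mathcal H$.

**Lemma 6.** *Let $N\ge1$, let $E=L/\epsilon^NL$ and let $\gamma:\mathbf C_+\to E$ be continuous. Let*
$$Y=\{(v,L')\in\mathbf C_+\times X_N;\ \gamma(v)\in L'/\epsilon^NL\}.$$
*Then any nonempty open and closed subset $Y_1$ of $Y$ projects onto $\mathbf C_+$.*

We choose $(v_0,L_0)\in Y_1$ and a cocharacter $\lambda$ such that $L_0$ is in the $G(A)$-orbit of $L_\lambda$. Let $I$ be the Zariski closure of the image of
$$G(A/\epsilon^{2N})\times\bigl((L\cap L_\lambda)/\epsilon^NL\bigr)\to E\times X_N,\qquad(g,\eta)\mapsto(\mathrm{Ad}(g)\eta,\mathrm{Ad}(g)L_\lambda).$$
Then $I$ is irreducible and contains $(\gamma(v_0),L_0)$. For any $(\eta,L')\in I$ we have $\eta\in L'/\epsilon^NL$, since this is a closed condition.

The first projection $\pi:I\to E$ is proper. It is also surjective. Indeed, $L\cap L_\lambda$ contains $A\otimes\mathfrak t$, and by Hensel's lemma any element of $L$ which is regular semisimple modulo $\epsilon$ is $G(A)$-conjugate to an element of $A\otimes\mathfrak t$. Thus the closed set $\pi(I)$ is dense in $E$.

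Let
$$I\xrightarrow{\ \pi_1\ }S\xrightarrow{\ \pi_2\ }E$$
be the Stein factorization of $\pi$. Here $\pi_1$ is proper and surjective with connected fibres, $S$ is irreducible, and $\pi_2$ is finite and surjective. A finite holomorphic map from a complex space of pure dimension $n$ to a complex manifold of dimension $n$ is open [GR]. Hence $\pi_2$ is open for the classical topology.

We form the fibre products of topological spaces
$$Y_I=\mathbf C_+\times_EI\subset Y,\qquad Y_S=\mathbf C_+\times_ES.$$
The map $Y_I\to Y_S$ is proper and surjective with connected fibres. The map $Y_S\to\mathbf C_+$ is proper and open.

The set $Y_1\cap Y_I$ is nonempty, open and closed in $Y_I$, so it is a union of fibres of $Y_I\to Y_S$. Its image in $Y_S$ and the image of its complement are therefore complementary closed sets. Thus its image in $Y_S$ is open and closed. It follows that its image in $\mathbf C_+$ is nonempty, open and closed, hence equal to $\mathbf C_+$. The lemma is proved.

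**Lemma 7.** *Let $x\in\mathcal F_c$, $v_0\in\mathbf C_+$, $u_0\in\Omega$ be such that $x_{v_0}\in\mathrm{Ad}(u_0)L$. Then $x'=\mathrm{Ad}(u_0^{v_0})^{-1}x$ lies in the same connected component of $\mathcal F_c$ as $x$.*

By 4(b) we have $x'\in\mathcal F_c$. Let $Z$ be its connected component. We choose $N$ with $u_0\in\Omega_N$. We apply Lemma 6 to $\gamma(v)=x_v\bmod\epsilon^NL$, which is continuous in $v$. Using 4(a), we identify $Y$ with
$$\{(v,u)\in\mathbf C_+\times\Omega_N;\ x_v\in\mathrm{Ad}(u)L\}.$$
By 4(b), the formula $\theta(v,u)=\mathrm{Ad}(u^v)^{-1}x$ defines a map $\theta:Y\to\mathcal F_c$. For real $t$ we have
$$\theta(v,u)(t)=\mathrm{Ad}\bigl(u(\zeta_v(t))\bigr)^{-1}x(t).\tag{a}$$
This is continuous in $(v,u)$. Since the elements of $\mathcal F_c$ have bounded degree, $\theta$ is continuous.

Thus $\theta^{-1}(Z)$ is open and closed in $Y$, and it contains $(v_0,u_0)$. By Lemma 6, for each $n\ge1$ there exists $u_n\in\Omega_N$ with $(i/n,u_n)\in\theta^{-1}(Z)$. Passing to a subsequence, we can assume that $u_n$ converges uniformly to some $u\in\Omega_N$.

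For real $t\ne0$ we have $\zeta_{i/n}(t)\to1$, hence $u_n(\zeta_{i/n}(t))\to u(1)=1$. By (a), $\theta(i/n,u_n)(t)\to x(t)$ for all such $t$. Hence $\theta(i/n,u_n)\to x$ in $\mathcal F_c$. Since $Z$ is closed, we have $x\in Z$. The lemma is proved.

**8.** We show:

(a) *If $c$ is hyperbolic, then $\mathcal F_c$ is connected.*

Let $x,x'\in\mathcal F_c$. By Lemma 3(b) we have $x'=\mathrm{Ad}(w)^{-1}x$ with $w\in K(z)$. The matrix entries of $w$ are bounded on $\mathbf R$, so $w$ has no poles in $\mathbf R\cup\{\infty\}$. We show by induction on the number of poles of $w$ in $\mathbf C_+$ that $x,x'$ lie in the same component.

If there are no such poles, then $w$ is a constant in the connected group $K$, and the claim is clear. Otherwise let $v\in\mathbf C_+$ be a pole. By 4(a) there exists $u\in\Omega$ with $w_v\in uG(A)$. Since $x'_v\in L$, we have $x_v\in\mathrm{Ad}(w_v)L=\mathrm{Ad}(u)L$. By Lemma 7, $x''=\mathrm{Ad}(u^v)^{-1}x$ lies in the component of $x$.

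Now $x'=\mathrm{Ad}(w')^{-1}x''$ where $w'=(u^v)^{-1}w\in K(z)$. The element $w'$ has no pole at $v$, and its other poles in $\mathbf C_+$ are those of $w$. By the induction hypothesis, $x'$ lies in the component of $x''$. This proves (a).

Together with 2(b) and 5(b), this proves part (b) of the theorem.

**9.** In this section and the next we assume that $a$ is regular. We recall from [K] that $d\chi$ is surjective at $y\in\mathfrak g$ if and only if $y$ is regular; in that case its kernel is $[\mathfrak g,y]$. Let $x\in V$. We show:

(a) *$d\Phi$ is surjective at $x$ if and only if $x(v)$ is regular for every $v\in\mathbf C$.*

(b) *If $x(v)$ is not regular for some $v\in\mathbf C-\mathbf R$, then the cokernel of $d\Phi$ at $x$ has dimension $\ge2$.*

(For $k=1$, (a) is Bolsinov's criterion [B].) We regard $x$ as a section of $\mathfrak g\otimes O(k)$ on the projective line, with value $a$ at $\infty$. The complexification of $d\Phi$ at $x$ is the map on global sections induced by
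$$d\chi_x:\mathfrak g\otimes O(k-1)\to\bigoplus_jO(kd_j-1).$$
If $x$ is everywhere regular, this map of vector bundles is surjective. Its kernel is the image of $\mathrm{ad}(x):\mathfrak g\otimes O(-1)\to\mathfrak g\otimes O(k-1)$. Being a quotient of $\mathfrak g\otimes O(-1)$, the kernel has $H^1=0$. Hence $d\Phi$ is surjective.

Since $kd_j\ge2$, the sections of $\bigoplus_jO(kd_j-1)$ take arbitrary values at any two given points. If $x(v)$ is not regular, the values at $v$ of the sections in the image lie in a proper subspace. This completes the proof of (a). If moreover $v\notin\mathbf R$, the same holds at the second point $\bar v$, since $x(\bar v)$ is also not regular. This proves (b).

**10.** We will use two facts from semialgebraic geometry (see [BCR]). A connected semialgebraic manifold remains connected when a semialgebraic subset of codimension $\ge2$ is removed. If the differential of a polynomial map has rank $\le n$ at every point of a semialgebraic set, then the image of that set has dimension $\le n$.

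Let $\mathfrak a^\circ$ be the set of regular elements of $\mathfrak a$. Let $\mathcal H^\circ$ be the set of all $c\in\mathcal C$ with $c(\mathbf R)\subset\chi(\mathfrak a^\circ)$. Then $V^\circ=\Phi^{-1}(\mathcal H^\circ)$ consists of all $x\in V$ such that $x(t)$ is regular for every real $t$. We show:

(a) *$\mathcal H^\circ$ is open in $\mathcal C$, connected, and dense in $\mathcal H$.*

The set $\chi(\mathfrak a^\circ)$ is open in $\mathbf R^r$. The map
$$(c,t)\mapsto\bigl(c_j(t)(1+t^2)^{-kd_j/2}\bigr)_j$$
extends continuously to $\mathcal C\times[-\infty,\infty]$, with values $\chi((\pm1)^ka)\in\chi(\mathfrak a^\circ)$ at $t=\pm\infty$. We have $c\in\mathcal H^\circ$ if and only if this map carries the compact set $\{c\}\times[-\infty,\infty]$ into $\chi(\mathfrak a^\circ)$. Hence $\mathcal H^\circ$ is open.

The set $\mathfrak p_{\mathrm{sing}}$ of nonregular elements of $\mathfrak p$ is the union of the $K$-orbits which meet the walls of $\mathfrak a$. Its dimension is at most $(r-1)+(2\nu-2)=\dim\mathfrak p-3$. For each real $t$, the map $V\to\mathfrak p$, $x\mapsto x(t)$ is affine and surjective. Hence $V-V^\circ$ has codimension $\ge2$, so that $V^\circ$ is connected and dense in $V$. By 5(b) we have $\Phi(V^\circ)=\mathcal H^\circ$ and $\Phi(V)=\mathcal H$. This proves (a).

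By 9(a) and 5(b), every point of $\mathcal H-\mathcal H^\circ$ is a critical value. By 9(a) and 9(b), the critical values in $\mathcal H^\circ$ form a semialgebraic subset of codimension $\ge2$. This subset is closed in $\mathcal H^\circ$, since $\Phi$ is proper. Using (a) we deduce:

(b) *$\mathcal R$ is open in $\mathcal C$, connected, and dense in $\mathcal H$.*

**11.** Let $\tau$ be the linear involution of $\mathfrak g$ which is the identity on $\mathfrak t$ and interchanges $e_\alpha,e_{-\alpha}$. It is an antiautomorphism, and $\chi\tau=\chi$ since both sides are invariant and agree on $\mathfrak t$. It acts on $V$ with fixed point set $V'$. Note that $\dim V'=k(r+\nu)=\dim\mathcal C$. We show:

(a) $\Phi(V')=\mathcal H$.

Assume first that $a$ is regular. (For $SU(n)$, a covering argument of the following kind is used in [LP].) At a point of $V'$, the differential $d\Phi$ vanishes on the $(-1)$-eigenspace of $\tau$. Hence $\Phi|_{V'}$ is a local diffeomorphism at any point of $V'$ where $d\Phi$ is surjective. Thus $V'\cap\Phi^{-1}(\mathcal R)\to\mathcal R$ is a proper local diffeomorphism. By 10(b) it is surjective, provided that its source is nonempty.

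Consider the element
$$x=az^k+\sum_{\alpha\text{ simple}}(e_\alpha+e_{-\alpha})\in V'.$$
All its values are regular, since the sum of $\sum_{\alpha\text{ simple}}e_{-\alpha}$ and any element of the positive Borel subalgebra is regular [K]. By 9(a), $\Phi(V')$ contains a nonempty open subset of $\mathcal C$. This subset lies in $\mathcal H$, hence it meets $\mathcal R$. We conclude that $\Phi(V')\supset\mathcal R$. Since $\Phi(V')$ is closed, (a) follows from 10(b).

Now let $a$ be arbitrary and let $c\in\mathcal H$. By 5(b) we have $c=\Phi(x)$ with $x\in V$. Choose regular elements $a_n\in\mathfrak a$ tending to $a$. By the case already treated, there exists $y_n\in a_nz^k+\mathfrak s[z]_{<k}$ with $\chi(y_n)=\chi(x+(a_n-a)z^k)$. By 2(a), a subsequence of $y_n$ converges. Its limit lies in $V'\cap\Phi^{-1}(c)$. This proves (a) and completes the proof of part (a) of the theorem.

We again assume that $a$ is regular. We choose distinct real numbers $t_1,\dots,t_k$ and write each $x\in V$ in the form
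$$x(z)=\prod_{m=1}^k(z-t_m)\cdot\Bigl(a+\sum_{m=1}^k\frac{x_m}{z-t_m}\Bigr),\qquad x_m\in\mathfrak p.$$
This identifies $V$ with $(\mathfrak k^*)^k$, which carries the product Lie–Poisson bracket. The components of $\Phi$ commute for this bracket ([MF] for $k=1$, [RS] in general), and $\tau$ changes the sign of the bracket.

Let $c\in\mathcal R$. By Section 8, $\Phi^{-1}(c)$ is a compact connected manifold; its dimension is $\dim V-\dim\mathcal C=k\nu$. On this fibre each $x_m$ is regular, and its $K$-orbit is determined by $c(t_m)$. So the fibre lies in one symplectic leaf, of dimension $2k\nu$.

The Hamiltonian vector fields of the components of $\Phi$ therefore span the tangent spaces of the fibre. Their flows define a transitive action $(s,x)\mapsto s\cdot x$ of a real vector space, so that the fibre is a torus. We have $\tau(s\cdot x)=(-s)\cdot\tau(x)$, and by (a), $\tau$ has a fixed point on the fibre. Taking this point as origin, $\tau$ becomes the inversion of the torus. Hence it has exactly $2^{k\nu}$ fixed points. Together with 10(b), this proves part (c) of the theorem.

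**12.** We prove part (d). We identify $V$ with $\mathfrak p$, so that $\mathcal O=\Phi^{-1}(\mathcal C_{\mathcal O})$. We show:

(a) *$\mathcal O-V^\circ$ has codimension $\ge2$ in $\mathcal O$.*

Let $\mathcal O_1$ be the set of all $x\in\mathcal O$ which commute with some nonzero element of $\mathfrak a$. Such an $x$ lies in one of the finitely many proper Levi subalgebras containing $\mathfrak t$. The intersection of $\mathcal O$ with such a subalgebra is a finite union of orbits of the corresponding subgroup of $K$, each of dimension $\le2\nu-2$. Hence $\mathcal O_1$ is closed, of codimension $\ge2$.

Consider the map
$$K\times(\mathcal O-\mathcal O_1)\times(\mathbf R-\{0\})\to\mathfrak p,\qquad(g,x,t)\mapsto\mathrm{Ad}(g)(x+ta).$$
At $(1,x,t)$ the image of its differential contains $[\mathfrak k,x]$ and $[\mathfrak k,x+ta]$, hence also $[\mathfrak k,a]$. An element of $\mathfrak p$ orthogonal to this image commutes with $a$ and with $x$. It therefore lies in $\mathfrak a$, and it is $0$ since $x\notin\mathcal O_1$. Thus our map is a submersion.

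It follows that the pairs $(x,t)\in(\mathcal O-\mathcal O_1)\times(\mathbf R-\{0\})$ with $x+ta\in\mathfrak p_{\mathrm{sing}}$ form a subset of codimension $\ge3$. Its projection to $\mathcal O$ has codimension $\ge2$. For $t=0$, the element $x+ta$ is regular by assumption. This proves (a).

By (a) and 10(a), the set $\mathcal H^\circ\cap\mathcal C_{\mathcal O}=\Phi(\mathcal O\cap V^\circ)$ is connected and open in $\mathcal C_{\mathcal O}$. The composition of $\Phi$ with $c\mapsto c(0)$ is $\chi$, which is a submersion along $\mathcal O$. Hence at any point of $\mathcal O$ the differentials of $\Phi:V\to\mathcal C$ and $\Phi:\mathcal O\to\mathcal C_{\mathcal O}$ have isomorphic cokernels. By 9(a) and 9(b), the set of regular values in $\Phi(\mathcal O)$ is obtained from $\mathcal H^\circ\cap\mathcal C_{\mathcal O}$ by removing a semialgebraic subset of codimension $\ge2$. It is therefore connected. This completes the proof of the theorem.

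**13.** We end with an example of a singular fibre. Assume that $\mathfrak g$ is simple, $a$ is regular and $k=2$. Let $x=(z^2+1)a$, $c=\Phi(x)$ and $X_{\epsilon a}=\{L'\in X;\epsilon a\in L'\}$. Let $\Lambda\subset\Omega$ be the group of all $\lambda(\epsilon)$, where $\lambda$ is a cocharacter of $T$. We show:

(a) *$\Phi^{-1}(c)$ is homeomorphic to $\Lambda\backslash X_{\epsilon a}$.*

The expansion of $x$ at $v=i$ is $-4(1-\epsilon)^{-2}\epsilon a$. By 4(a) and 4(b), the formula $\mathrm{Ad}(u)L\mapsto\mathrm{Ad}(u^i)^{-1}x$ defines a continuous map $X_{\epsilon a}\to\Phi^{-1}(c)$. Two loops $u,u'$ have the same image if and only if $u'u^{-1}$ takes values in $T$, that is, $u'u^{-1}\in\Lambda$.

Now let $x'\in\Phi^{-1}(c)$ and write $x'=\mathrm{Ad}(w)^{-1}x$ with $w\in K(z)$. For $v\in\mathbf C_+-\{i\}$, the lattice $\mathrm{Ad}(w_v)L$ contains $a$. Hence it is one of the $L_\lambda$; this follows from the Iwasawa decomposition of $G(F)$, since the orbit map $U\to a+\mathrm{Lie}\,U$ is an isomorphism for a maximal unipotent subgroup $U$ normalized by $T$. Multiplying $w$ on the left by $\lambda(\zeta_v)^{-1}$ removes the poles $v,\bar v$ and does not change $x'$. So we can assume that $w$ has no poles outside $\{i,-i\}$.

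Since $w(\infty)$ centralizes $a$, we can also assume that $w(\infty)=1$. Then $w=u^i$ with $u\in\Omega$. We thus have a continuous bijection $\Lambda\backslash X_{\epsilon a}\to\Phi^{-1}(c)$. Its source is compact by [KL, §3], and (a) follows.

By [L2], $X_{\epsilon a}$ has a fundamental domain for $\Lambda$ which is isomorphic to $\mathrm{Lie}\,U$. Hence this fibre is a continuous bijective image of $\mathbf C^\nu$. For $K=SU(2)$ it is a pinched torus.

## References

[B] A. V. Bolsinov, *Compatible Poisson brackets on Lie algebras and completeness of families of functions in involution*, Math. USSR-Izv. 38 (1992).

[BCR] J. Bochnak, M. Coste and M.-F. Roy, *Real algebraic geometry*, Springer, 1998.

[BI] A. Bolsinov and A. Izosimov, *Singularities of bi-Hamiltonian systems*, Comm. Math. Phys. 331 (2014).

[BIT] A. Bolsinov, A. Izosimov and D. Tsonev, *Finite-dimensional integrable systems: a collection of research problems*, J. Geom. Phys. 115 (2017).

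[BO] A. Bolsinov and A. Oshemkov, *Bi-Hamiltonian structures and singularities of integrable systems*, Regul. Chaotic Dyn. 14 (2009).

[D] B. A. Dubrovin, *Matrix finite-zone operators*, J. Soviet Math. 28 (1985).

[GR] H. Grauert and R. Remmert, *Coherent analytic sheaves*, Springer, 1984.

[H] C. Hanselka, *Characteristic polynomials of symmetric matrices over the univariate polynomial ring*, J. Algebra 487 (2017).

[HV] J. W. Helton and V. Vinnikov, *Linear matrix inequality representation of sets*, Comm. Pure Appl. Math. 60 (2007).

[K] B. Kostant, *Lie group representations on polynomial rings*, Amer. J. Math. 85 (1963).

[KL] D. Kazhdan and G. Lusztig, *Fixed point varieties on affine flag manifolds*, Israel J. Math. 62 (1988).

[L1] G. Lusztig, *Singularities, character formulas, and a q-analog of weight multiplicities*, Astérisque 101–102 (1983).

[L2] G. Lusztig, *Remarks on affine Springer fibres*, arXiv preprint (2019).

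[LP] A. Leykin and D. Plaumann, *Determinantal representations of hyperbolic curves via polynomial homotopy continuation*, Math. Comp. 86 (2017).

[LPR] A. S. Lewis, P. A. Parrilo and M. V. Ramana, *The Lax conjecture is true*, Proc. Amer. Math. Soc. 133 (2005).

[MF] A. S. Mishchenko and A. T. Fomenko, *Euler equations on finite-dimensional Lie groups*, Math. USSR-Izv. 12 (1978).

[N] W. Nuij, *A note on hyperbolic polynomials*, Math. Scand. 23 (1968).

[PS] A. Pressley and G. Segal, *Loop groups*, Oxford Univ. Press, 1986.

[RS] A. G. Reyman and M. A. Semenov-Tian-Shansky, *Group-theoretical methods in the theory of finite-dimensional integrable systems*, in: Dynamical Systems VII, Springer, 1994.

[S] C. Scheiderer, *Hasse principles and approximation theorems for homogeneous spaces over fields of virtual cohomological dimension one*, Invent. Math. 125 (1996).

[TU] C.-L. Terng and K. Uhlenbeck, *Bäcklund transformations and loop group actions*, Comm. Pure Appl. Math. 53 (2000).

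[V] V. Vinnikov, *Self-adjoint determinantal representations of real plane curves*, Math. Ann. 296 (1993).
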